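\documentclass{amsart}
\usepackage{amssymb}
\def\bR{\mathbb{R}}
\def\W{\mathcal{W}}
\def\Y{\mathcal{Y}}
\def\Ric{\mathrm{Ric}}
\def\rk{\mathrm{rk}\,}
\def\ve{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Positive twisted scalar curvature in dimension three]
{The Classification of Positive Twisted Scalar Curvature on Closed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to deformation the metrics and unitary connections on a closed oriented three-manifold for which the curvature term in the Lichnerowicz formula of the twisted Dirac operator is positive. In every rank, the connection can be made flat without losing positivity. A complete invariant is given by representations of the finite free factors of the fundamental group.
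\end{abstract}

\maketitle

\section{Introduction}
Most applications of the Dirac operator to scalar curvature rest on the positivity of a single endomorphism. Let $(M,g)$ be a spin manifold with scalar curvature $R$, and let $E$ be a Hermitian bundle with a unitary connection $A$ of curvature $F$. The twisted Dirac operator satisfies
$$D_E^2=\nabla^*\nabla+\W\,,\qquad \W=\frac R4+\Phi\,,\qquad \Phi=\sum_{i<j}e_i\cdot e_j\otimes F(e_i,e_j)\,.$$
The endomorphism $4\W$ is the \emph{twisted scalar curvature}. We call the pair $(g,A)$ \emph{positive} if $\W>0$ everywhere. The obstructions of M.~Gromov and H.~B.~Lawson \cite{GL1}, the $K$-area inequality \cite{Gro} and the comparison theorems of \cite{Lla,GS} all come from index obstructions to positivity. This raises the problem of determining which positive pairs exist, and when two of them can be deformed into each other.

For line bundles on simply connected manifolds of dimension at least five, the existence problem was treated by B.~Botvinnik and J.~Rosenberg \cite{BR}, in the spin$^c$ setting. In dimension three, the untwisted problem is solved. By G.~Perelman's work \cite{P1,P2}, a closed connected oriented three-manifold with $R>0$ has the form
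\begin{equation}\label{sum}
M=S^3/\Gamma_1\,\#\cdots\#\,S^3/\Gamma_a\,\#\,b\,(S^2\times S^1)\,.
\end{equation}
F.~C.~Marques \cite{Mar} proved that its moduli space of metrics with $R>0$ is connected, and R.~Bamler and B.~Kleiner \cite{BK} proved that the space of these metrics is contractible. A connection on a line bundle with torsion Chern class can be made flat by scaling its curvature. No such scaling exists in higher rank, and to our knowledge no deformation result was available there.

In the present paper we solve the problem in dimension three, for all ranks. Since $\Phi$ is traceless, positivity implies $R>0$, so $M$ has the form \eqref{sum}. Two positive pairs are \emph{equivalent} if, after a unitary identification of the bundles over the identity of $M$, they are joined by a path of positive pairs.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented three-manifold as in \eqref{sum}.
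\begin{enumerate}
\item Every positive pair is equivalent to one whose connection is flat.
\item Restricting the holonomy of that flat connection to the groups $\Gamma_i$ gives a bijection between equivalence classes of positive pairs of rank $r$ and families $(\pi_1,\ldots,\pi_a)$, where $\pi_i$ is an isomorphism class of $r$-dimensional unitary representations of $\Gamma_i$.
\end{enumerate}
\end{thm}

For instance, one gets the following numbers of classes.
\medskip
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|}
\hline
Manifold & Number of classes in rank $r$\\ \hline
$S^3$, \ $S^2\times S^1$ & $1$\\ \hline
Lens space $L(p,q)$ & $\binom{p+r-1}{r}$\\ \hline
$\bR P^3\,\#\,\bR P^3$ & $(r+1)^2$\\ \hline
Poincar\'e sphere, $r=2$ & $3$\\ \hline
\end{tabular}
\end{center}
\medskip

Both the inequality and the dimension are optimal. Pull back the Hopf line bundle of $S^2$, with its invariant connection, to a product of round spheres $S^2\times S^{n-2}$. This bundle has no flat connection, although $\W\geq0$ for $n=3$, and $\W>0$ for $n\geq4$.

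We let $g$ evolve by the Ricci flow and $A$ by the Yang--Mills flow of the evolving metric. Unlike in the Ricci Yang--Mills flow of J.~Streets and A.~Young (see \cite{Str}), the connection does not act on the metric. The main new fact is that this system preserves $\W>0$ in dimension three. We then show that the connection becomes flat at the singularities of the metric. The surgeries are undone by the method of Marques. Finally the classes are separated by eta invariants, used as B.~Botvinnik and P.~Gilkey \cite{BG} used them for metrics.

\section{Preliminaries for the proof}
From now on, manifolds are oriented and of dimension three, and the rank $r$ is fixed.

\subsection{The curvature endomorphism}
Let $(e_1,e_2,e_3)$ be a positive orthonormal basis, and let $c_k$ be Clifford multiplication by $e_k$. The triple $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$. We use the spinor module in which $c_k^2=-1$ and $c_ic_j=c_k$; the other one corresponds to the opposite orientation. Set
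$$f_k=F(e_i,e_j)\,,\qquad P=\sum_k f_k^*f_k\,,\qquad\text{so that}\quad \Phi=\sum_kc_k\otimes f_k\,.$$
Norms of endomorphisms are operator norms.

\begin{lem}\label{alg}\leavevmode
\begin{description}
\item[A1] $\Phi^2=P+\sum_kc_k\otimes[f_i,f_j]$, and $P\leq|\Phi|^2$.
\item[A2] If $\Phi\geq-\lambda$, then $|f_k|\leq\lambda$ and $|\Phi|\leq3\lambda$.
\item[A3] Let $\psi$ be a unit vector with $\Phi\psi=\ve\lambda\psi$, where $\ve=\pm1$, and set $p_k=\ve\langle(c_k\otimes f_k)\psi,\psi\rangle$. Then $\sum p_k=\lambda$ and $|p|^2\leq\langle P\psi,\psi\rangle$. If $\lambda=|\Phi|$, all the $p_k$ are nonnegative.
\item[A4] Let $u$ be a linear map between oriented Euclidean $3$-spaces, with $\det u\geq0$. If $\Phi(F)\geq-\lambda$, then $\Phi(u^*F)\geq-|u|^2\lambda$.
\end{description}
\end{lem}
\begin{proof}See the Appendix.\end{proof}

At a given point, we take $(e_k)$ to be an eigenbasis of $\Ric$. Let $K_k$ be the sectional curvature of the plane $e_k^\perp$. We write
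$$K=(K_1,K_2,K_3)\,,\qquad K_{\max}=\max_kK_k\,,\qquad s=\sum_kK_k=\frac R2\,,\qquad w=\frac{4|\Phi|}R\,.$$
The function $w$ is scale invariant. If $R>0$ and $w<1$, the pair is positive. Conversely, a positive pair has $w<3$ by \textbf{A2}.

\subsection{The coupled flow}
We consider the system
\begin{equation}\label{flow}
\partial_tg=-2\,\Ric\,,\qquad\partial_tA=-d_A^*F\,.
\end{equation}
Time derivatives of tensors are taken in orthonormal frames evolving by $\partial_te_k=\Ric(e_k)$. Set $\Delta=-\nabla^*\nabla$ and $\Box=\partial_t-\Delta$. R.~Hamilton's equations \cite{H1,H2} read
\begin{equation}\label{ham}
(\Box K)_k=2(K_k^2+K_iK_j)\,,\qquad \Box R=2(s^2+|K|^2)\,,
\end{equation}
where $K$ is viewed as the tensor $\frac R2g-\Ric$.

By the Bianchi identity, $\partial_tF=-(d_Ad_A^*+d_A^*d_A)F$. The Weitzenb\"ock formula \cite{BL}, applied to the $1$-form $*F$, gives
$$(\partial_tF)(e_i,e_j)=(\Delta f)_k-\Ric_{kk}f_k-2[f_i,f_j]\,.$$
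The motion of the frame adds $(\Ric_{ii}+\Ric_{jj})f_k$. Hence, using \textbf{A1},
\begin{align}
(\Box f)_k&=2K_kf_k-2[f_i,f_j]\,,\label{evf}\\
\Box\Phi&=2\sum_kK_k\,c_k\otimes f_k+2P-2\Phi^2\,.\label{evphi}
\end{align}

The local theory of \eqref{flow} is the standard one. Given the Ricci flow, the connection exists for a short time by gauge fixing. By \eqref{evf} and the Bernstein--Shi estimates, bounds on both curvatures in a parabolic neighborhood give interior bounds on all their covariant derivatives. So $A$ extends smoothly wherever both curvatures stay bounded. Moreover, if a sequence of pointed Ricci flows converges smoothly and the curvatures $F$ are locally uniformly bounded, a subsequence of the connections converges modulo gauge.

\subsection{Almost flat connections}
A \emph{piece} is a compact connected Riemannian manifold whose boundary, possibly empty, consists of spheres with given disjoint collars. A family of pieces is \emph{precompact} if every sequence in it has a subsequence converging in $C^1$, collars included, up to diffeomorphisms.

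\begin{lem}\label{flat}
Let $\Y$ be a precompact family of pieces, and let $\eta>0$. There is $\eta'>0$ such that every connection with $|F|\leq\eta'$ on a piece $Y\in\Y$ can be written $A=A'+a$, with $A'$ flat and $|a|\leq\eta$. If $A$ is flat on the collars, one can take $a=0$ near $\partial Y$.
\end{lem}
\begin{proof}
Consider a sequence with $\sup|F|\to0$. After extraction, the manifold is fixed and the metrics converge. The first Chern classes are eventually torsion, so we may also fix the bundle. By K.~Uhlenbeck's theorem \cite{Uhl}, \cite[Theorem~A]{Weh}, a subsequence converges modulo gauge, weakly in $W^{1,4}$ and hence uniformly, to a flat connection. This limit may be taken smooth, and the gauge transformations may be approximated in $C^1$ by smooth ones. The first assertion follows by contradiction.

Suppose that $A$ is flat on a collar. As the collar is simply connected, in an $A'$-parallel frame one has $a=\gamma^{-1}d\gamma$, with $\gamma$ close to $1$ in $C^1$. Transform $A'$ by $\exp(\chi\log\gamma)$, where $\chi$ is supported in the collar and equals $1$ near $\partial Y$. The new difference $A-A'$ is still small, and vanishes near $\partial Y$.
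\end{proof}

For a function $\tau$ with values in $[0,1]$, the curvature of $A'+\tau a$ is
\begin{equation}\label{cut}
\tau F+d\tau\wedge a-\tau(1-\tau)\,a\wedge a\,.
\end{equation}
Thus, for a fixed cut-off function $\chi$, the curvature stays small along the path $A-\sigma\chi a$, $0\leq\sigma\leq1$. The endpoint is flat on the interior of $\{\chi=1\}$.

\section{The case of smooth flows}

\subsection{Preservation of positivity}
\begin{prop}\label{pres}
Let $0<\alpha<1$. On a closed manifold with $R>0$, the inequality
\begin{equation}\label{cone}
\W\geq\alpha K_{\max}
\end{equation}
is preserved by \eqref{flow}. In particular, the connection exists as long as the Ricci flow does.
\end{prop}
\begin{proof}
Let $\mu$ be the least eigenvalue of $\W$. It suffices to show that the minimum $v$ of $\mu/K_{\max}$ is nondecreasing while $0<v<1$. Consider a point where it is attained, and number the basis so that $K_3=K_{\max}$. Set $m=K_1+K_2$ and $\lambda=s/2-\mu$. Let $\psi$ be a unit vector with $\Phi\psi=-\lambda\psi$. By \eqref{ham}, \eqref{evphi} and \textbf{A3},
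\begin{align*}
\langle(\Box\W)\psi,\psi\rangle&\geq\tfrac12(s^2+|K|^2)-2K\cdot p+2|p|^2-2\lambda^2\\
&=\tfrac12|K-2p|^2+2(K_3+m)\mu-2\mu^2\,.
\end{align*}
By \textbf{A2}, $p_3\leq\lambda$, that is, $K_3-2p_3\geq2\mu-m$. So if $m\leq2\mu$, the last expression is at least
$$\tfrac12(2\mu-m)^2+2(K_3+m)\mu-2\mu^2=2K_3\mu+\tfrac12m^2\,.$$
If $m\geq2\mu$, it is at least $2K_3\mu+m\mu$, and $m\mu=vmK_3\geq vm^2/2$. Since $4K_1K_2\leq m^2$, in both cases
$$\langle(\Box\W)\psi,\psi\rangle\geq v\left(2K_3^2+\tfrac12m^2\right)\geq v\,(\Box K)_3\,.$$
Extend $\psi$ and $e_3$ by radial parallel transport, and keep them constant in time in the evolving frames. The function $\langle\W\psi,\psi\rangle-vK(e_3,e_3)$, with $v$ frozen, has a spatial minimum at the point. Its time derivative is therefore nonnegative there. This holds for every choice realizing $v$, and the monotonicity follows, cf.\ \cite[\S3]{H2}. The last assertion results from $w<3$ and \textbf{A1}.
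\end{proof}

\subsection{A maximum principle for $w$}
Set $L=\Box-2\langle\nabla\log R,\nabla\,\cdot\,\rangle$.

\begin{prop}\label{sub}
Along a positive solution of \eqref{flow}, $Lw\leq0$ in the sense of support functions. If $w$ is a nonzero constant on an open subset of space-time, then at each point of that subset, for a suitable numbering, $K=(0,0,s)$ and $|f_3|=|\Phi|$.
\end{prop}
\begin{proof}
Where $w=0$, the zero function is a support function. At any other point, take $\psi$, $\ve$ and $p$ as in \textbf{A3}, with $\lambda=|\Phi|=ws/2$. Write $p=wq/2$. Then $q_k\geq0$ and $\sum q_k=s$, so $|q|\leq s$.

Extend $\psi$ as above and set $u=\ve\langle\Phi\psi,\psi\rangle$. The smooth function $4u/R$ touches $w$ from below at the point. There, by \eqref{evphi},
$$\Box u=2K\cdot p+2\ve\big(\langle P\psi,\psi\rangle-\lambda^2\big)\,.$$
The last term is nonpositive if $\ve=1$, by \textbf{A1}. It is at most $2(\lambda^2-|p|^2)$ if $\ve=-1$, by \textbf{A3}. Put $\beta=1$ in the first case and $\beta=1-w$ in the second. Positivity of $\W$ gives $\beta>0$. Now \eqref{ham} yields
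$$L\Big(\frac{4u}R\Big)=\frac4R\Big(\Box u-\frac w4\,\Box R\Big)\leq-\frac{2w}R\Big(|K-q|^2+\beta\,(s^2-|q|^2)\Big)\leq0\,.$$

If $w$ is locally constant, $4u/R$ has a local maximum at the point, so the left side is nonnegative. Hence $K=q$, and $q$ has only one nonzero entry, say $q_3$. Then $|f_3|\geq p_3=|\Phi|$, and \textbf{A1} gives the reverse inequality.
\end{proof}

\section{The case of $\kappa$-solutions}
A $\kappa$-solution is a complete nonflat Ricci flow, defined for $t\leq0$, which has bounded nonnegative curvature and is $\kappa$-noncollapsed at all scales. We use two facts from \cite[\S11]{P1} and \cite[Chapter~9]{MT}. For fixed $\kappa$, the pointed $\kappa$-solutions with $R=1$ at the base point form a compact set. A $\kappa$-solution whose sectional curvature is not strictly positive is covered by the round shrinking cylinder $S^2\times\bR$.

\begin{prop}\label{liou}
If a solution of \eqref{flow} over a $\kappa$-solution satisfies \eqref{cone} for some $\alpha>0$, its connection is flat.
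\end{prop}
\begin{proof}
Suppose that $\theta:=\sup w>0$; recall that $\theta\leq3$. Rescale at points where $w$ tends to $\theta$ and pass to a limit. As \eqref{cone} is closed and scale invariant, we may assume that $\theta$ is attained at time $0$. By Proposition~\ref{sub} and the strong maximum principle, $w\equiv\theta$, and so $K=(0,0,s)$.

After passing to a cover, we are on the cylinder, with $e_3$ along the axis. One has $|f_3|=|\Phi|=\lambda$, where $\lambda=\theta R/4$ depends only on $t$ and satisfies $\lambda'=R\lambda$. Since $\W>0$, \textbf{A2} gives $|f_3|<R/4$. Hence $0<\theta<1$.

The Hermitian endomorphisms $B_\pm=\lambda\pm\sqrt{-1}\,f_3$ of $E$ are nonnegative, and at each point one of them has a kernel. By \textbf{A1}, for $y\in E$,
$$|\langle[f_1,f_2]y,y\rangle|\leq|f_1y|^2+|f_2y|^2\leq\langle B_+B_-y,y\rangle\leq2\lambda\langle B_\pm y,y\rangle\,.$$
As $e_3$ is parallel and $2K_3=R$, equation \eqref{evf} implies
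$$\Box B_\pm\geq(R-4\lambda)B_\pm\geq0\,.$$
By Hamilton's strong maximum principle \cite[\S8]{H2}, at some negative time the kernel of $B_+$ or of $B_-$ is a nonzero parallel subbundle. Along a sphere $S^2\times\{z\}$, its curvature is the scalar $\pm\sqrt{-1}\,\lambda$ times the area form. Its holonomy around a disc of area $\mathcal A$ is therefore $\exp(\mp\sqrt{-1}\,\lambda\mathcal A)$. Let the disc exhaust the sphere, whose area is $8\pi/R$. We get $\exp(2\pi\sqrt{-1}\,\theta)=1$, a contradiction.
\end{proof}

We call a point $(x,t)$ of a solution of \eqref{flow} \emph{$\epsilon$-modelled} if, after rescaling so that $R(x,t)=1$, the solution is smooth on the backward parabolic neighborhood of radius and duration $\epsilon^{-1}$, and the metric there is $\epsilon$-close in $C^{[1/\epsilon]}$ to a $\kappa$-solution.

\begin{cor}\label{small}
Given $\kappa,\alpha,\eta,d>0$, there is $\epsilon>0$ with the following property. If a solution satisfies \eqref{cone} and $(x,t)$ is $\epsilon$-modelled, then at time $t$ one has $w\leq\eta$ on the ball of radius $d\,R(x,t)^{-1/2}$ about $x$.
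\end{cor}
\begin{proof}
Counterexamples with $\epsilon\to0$ would subconverge to a nonflat solution contradicting Proposition~\ref{liou}.
\end{proof}

\section{The case of flows with surgery}

\subsection{Results on the Ricci flow}
We use Perelman's flow with surgery in the form given in \cite{MT}. A neck is parametrized by $S^2\times I$, its metric being close, after rescaling, to the cylinder with $R=1$. Its \emph{core} is $S^2\times[-\ell,\ell]$ and its \emph{segment} is $S^2\times[-3\ell,3\ell]$. Here $\ell$ is a universal constant, large enough for the operations in \textbf{S1} and \textbf{S4} to take place in the core.

Fix an initial metric with $R>0$. There are constants $\kappa,r_0>0$ such that, for every small $\delta>0$, there is a flow with surgery with the properties below. We write $\rho=\delta r_0$. The surgery scale $h\leq\delta\rho$ is chosen small enough in terms of $\delta$.
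\begin{description}
\item[S1] There are finitely many singular times, and the manifold is empty after the last one. At a singular time $T$, the metrics converge smoothly on an open set. This set contains finitely many disjoint $\delta$-necks with $R=h^{-2}$ at their centers, and a compact domain $Z$ bounded by their central spheres. The flow restarts from $Z$ with caps attached, the old metric being changed only in the cores. On the segments and the caps, $K_{\max}\leq R$.
\item[S2] For $t<T$ close to $T$, the closure $X$ of the complement of $Z$ satisfies $R\geq\rho^{-2}/2$ and is covered by canonical neighborhoods. It can be cut into pieces along the central spheres of finitely many further necks, all the segments being disjoint. After rescaling, these pieces and all the segments have $R$ comparable to $1$ and lie in a precompact family independent of $\delta$.
\item[S3] Given $\epsilon>0$, if $Q$ is large enough and then $\delta$ is small enough, the following holds at every point where $R=Q$, and at the center of every surgery neck. The rescaled backward parabolic neighborhood of radius and duration $\epsilon^{-1}$ meets no earlier surgery, and is $\epsilon$-close to a $\kappa$-solution.
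\item[S4] Cut a sufficiently precise neck, cap both sides, and form the Gromov--Lawson connected sum \cite{GL2} at the two tips. The result is joined to the original metric through metrics with $R>0$ which are unchanged outside the core. Moreover, Gromov--Lawson sums can be formed continuously along compact paths of metrics, inside arbitrarily small balls.
\end{description}
For \textbf{S1}, see \cite[\S\S4--6]{P2} and \cite[Chapters~13--17]{MT}. Property \textbf{S2} follows from the description in \cite[Appendix]{MT} of regions covered by canonical neighborhoods: each component is a single closed canonical neighborhood, or a chain of necks with at most two caps. The first case of \textbf{S3} is Perelman's blow-up argument \cite[12.1]{P1}, \cite[4.2]{P2}, at scales much larger than $h$; see also \cite[\S5]{KL}. The second case is established in the proof of \cite[4.3]{P2}, where the limit is shown to be the round cylinder for all negative times. Property \textbf{S4} is due to Marques \cite[\S6]{Mar}.

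\subsection{Surgery on the connection}
Let $(g,A)$ be a positive pair. Choose $\alpha\in(0,1/8]$ such that \eqref{cone} holds. We fix the other constants in the following order.

First choose $\eta_0\in(0,1/4]$ with this property. If $w\leq2\eta_0$ on a region $X$ as in \textbf{S2}, and the connection is flat on its boundary collars, then the connection can be made flat on $X$, relative to a neighborhood of $\partial X$, keeping $w<1$. This is possible by Lemma~\ref{flat} and \eqref{cut}: one flattens the connection first on the cores of the additional necks, and then on each piece.

By the same lemma, choose $\eta_1\leq\eta_0$ such that, if $w\leq\eta_1$ on a segment, the path $A-\sigma\chi a$ satisfies $w\leq\eta_0$ there. Here $\chi$ has compact support in the interior of the segment and equals $1$ on $S^2\times[-2\ell,2\ell]$.

Next take $\epsilon$ from Corollary~\ref{small}, for $\eta_1$ and for $d$ large enough to cover a segment. Finally choose $Q>\max R(g)$ and $\delta$ as in \textbf{S3}, for a precision much finer than $\epsilon$, and with $\rho^{-2}/2>Q$.

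Between singular times, let $A$ follow \eqref{flow}. At a singular time, replace the limit connection by $A-\chi a$ on each surgery segment. The new connection is flat on the core, hence trivial there, and we extend it trivially over the cap.

\begin{lem}\label{surg}
This construction can be carried out up to the extinction time. Inequality \eqref{cone} holds throughout, and $w\leq\eta_0$ wherever $R\geq Q$.
\end{lem}
\begin{proof}
Assume that this is so up to the beginning of a smooth time interval. By Proposition~\ref{pres}, the connection exists and satisfies \eqref{cone} on that interval. As $w<3$, it converges at the final time wherever the metric does.

Points where $R=Q$ and centers of surgery necks are $\epsilon$-modelled. Indeed, the connection has only been modified within distance $O(h)$ of earlier caps, and by \textbf{S3} a much larger parabolic neighborhood meets none of these. Hence $w\leq\eta_1$ on $\{R=Q\}$ and on the surgery segments. Proposition~\ref{sub} and the maximum principle on $\{R\geq Q\}$ then give $w\leq\eta_0$ on that set.

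By the choice of $\eta_1$, the next surgery can be performed, and it leaves $w\leq\eta_0$ on the modified region. There $\W\geq R/8\geq\alpha K_{\max}$, by \textbf{S1}. This completes the induction.
\end{proof}

\subsection{Undoing the surgeries}
We say that a positive pair, on a closed manifold which may be disconnected or empty, is \emph{good} if it is equivalent to one with a flat connection.

\begin{lem}\label{point}
Let $(g_0,A_0)$ be a good pair, with $A_0$ flat near finitely many given points. Then the deformation to a flat connection may be chosen flat on a fixed neighborhood of these points.
\end{lem}
\begin{proof}
Let $(g_\sigma,A_\sigma)$ be any such deformation. By compactness, $\Phi\geq-\theta R/4$ along it, for some $\theta\in(0,1)$. Choose $b_0>1$ with $b_0^2\theta<1$. For small $d>0$, take a smooth function $\zeta$ which vanishes near $0$ and satisfies
$$0\leq\zeta(y)\leq y\,,\qquad0\leq\zeta'\leq b_0\,,\qquad\zeta(y)=y\quad\text{for }y\geq d\,.$$
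Let $\varphi_\sigma$ be the map which applies $\zeta$ to the radial coordinate in $g_\sigma$-normal coordinates about each point, and is the identity elsewhere. Identify $\varphi_\sigma^*E$ with $E$ by radial parallel transport.

One has $\det d\varphi_\sigma\geq0$. Moreover $|d\varphi_\sigma|\leq b_0+o(1)$ and $R\circ\varphi_\sigma/R\to1$ uniformly as $d\to0$. By \textbf{A4}, the pairs $(g_\sigma,\varphi_\sigma^*A_\sigma)$ are positive for small $d$. They are flat near the points, the first one is $(g_0,A_0)$, and the last connection is flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(1)]
We use descending induction on the singular times, starting from the empty manifold. Suppose that the pair obtained just after the singular time $T$ is good. Since the smooth flow is a path of positive pairs, it suffices to prove that $(g(t),A(t))$ is good for some $t<T$ close to $T$.

On each surgery segment, let $A'$ be the flat connection used at time $T$. Deform $A(t)$ linearly to $A(t)-\chi\,(A(t)-A')$. For $t$ close to $T$, this keeps $w\leq2\eta_0$ on the segments. By Lemma~\ref{surg} and \textbf{S2}, the same bound holds on $X$. By the choice of $\eta_0$, we may further deform the connection, inside $X$, until it is flat on $X$.

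Now cut and cap $g(t)$ along the surgery necks, using the charts of time $T$. This gives closed manifolds $\widehat Z$ and $\widehat X$, and the connection on $\widehat X$ is flat. As $t\to T$, the pair on $\widehat Z$ converges smoothly to the pair from which the flow restarts. It is therefore good for $t$ close to $T$.

By \textbf{S4}, we can deform $g(t)$ inside the cores to the Gromov--Lawson sum of $\widehat Z$ and $\widehat X$ at the corresponding tips. The connection is flat on the cores, so there $\W=R/4>0$ during this deformation.

Finally, deform the pair on $\widehat Z$ to one with a flat connection, keeping the connection flat near the tips by Lemma~\ref{point}. Form the connected sums with the fixed pair on $\widehat X$ inside these flat neighborhoods. Glue the bundles by the parallel trivializations extending fixed frames at the tips. This is a path of positive pairs, and its last connection is flat.
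\end{proof}

\section{The invariants of a positive pair}

\subsection{Eta invariants}
\begin{proof}[Proof of Theorem~\ref{main}\,(2)]
The group $\pi_1(M)$ is the free product of the $\Gamma_i$ and a free group. So every family $(\pi_i)$ comes from a flat bundle, which is positive for any metric with $R>0$. As $\mathrm U(r)$ is connected, two representations with isomorphic restrictions to each $\Gamma_i$ are joined by a path of representations. The space of metrics with $R>0$ is connected \cite{BK}. Hence two flat pairs with the same family $(\pi_i)$ are equivalent.

It remains to show that $(\pi_i)$ is an invariant. Fix a spin structure. For a positive pair and a flat Hermitian bundle $V$, set
$$I(V)=\eta(D_{E\otimes V})-\rk V\cdot\eta(D_E)\,.$$
Both operators are invertible, because $\W>0$. So along a path of positive pairs their eta invariants vary by local integrals, and these cancel since $V$ is flat \cite{APS}. Thus $I(V)$ depends only on the equivalence class.

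We compute it when $E$ is flat and $g$ is obtained by $0$-surgeries from the round metrics on $Y=S^3\sqcup\bigsqcup_iS^3/\Gamma_i$. The trace of these surgeries carries a metric with $R>0$ which is a product near the boundary \cite{Gaj}. The spin structure and the flat bundles extend over it. By the index theorem of \cite{APS} and the Lichnerowicz formula, $I(V)$ has the same value on $M$ and on $Y$. The formula for the eta invariant of a spherical space form \cite{Don,BG} now gives
$$I(V)=\sum_i\frac1{|\Gamma_i|}\sum_{\gamma\in\Gamma_i\setminus\{1\}}\chi_E(\gamma)\,\big(\chi_V(\gamma)-\rk V\big)\,\eta_\gamma\,.$$
Here $\chi_E$ and $\chi_V$ are the characters of the holonomies, and $\eta_\gamma$ is a class function with $|\eta_\gamma|=2\det_{\bR^4}(1-\gamma)^{-1/2}\neq0$.

Let $V$ range over the representations that factor through the projection $\pi_1(M)\to\Gamma_i$. Only the $i$-th sum remains, and the functions $\chi_V-\rk V$ span the class functions on $\Gamma_i$ vanishing at $1$. So $I$ and $r$ determine $\chi_E$ on $\Gamma_i$, and hence $\pi_i$.
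\end{proof}

\subsection{The spinor bundle of the three-sphere}
\begin{cor}\label{loop}
Let $g$ be a metric with $\Ric>0$ on $S^3$, and let $\nabla$ be its spinor connection. Modulo gauge, there is a loop of pairs through $(g,\nabla)$ all of whose other members are positive, and which defines a bundle over $S^3\times S^1$ with $c_2=\pm1$.
\end{cor}
\begin{proof}
Let $E$ be the spinor bundle, with the connection $\nabla^\sigma_X=\nabla_X+\sigma X\cdot$. Then $f_k=-\frac12(K_k-4\sigma^2)c_k$. The eigenvalues of $\W$ are $6\sigma^2$ and the three numbers $\Ric_{kk}-2\sigma^2$. So the pair is positive for $0<|\sigma|\leq\sigma_0$, if $\sigma_0$ is small.

For $\sigma=0$, the kernel of $D_E$ consists of the even harmonic forms. It is spanned by the parallel section $\psi_0$ with $(c_k\otimes c_k)\psi_0=\psi_0$. For general $\sigma$, one has $D_E\psi_0=3\sigma\psi_0$. The spectral flow over $[-\sigma_0,\sigma_0]$ is therefore $1$. By Theorem~\ref{main}, the two endpoints are equivalent. This closes the loop through invertible operators, and the index theorem gives $c_2=\pm1$.
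\end{proof}

\begin{remark}
G.~Frenck, T.~Schick and L.~Sch\"onlinner \cite{FSS} ask for representatives of odd $K$-theory classes adapted to a general metric with nonnegative curvature operator, in order to extend \cite{GS} to odd dimensions. Corollary~\ref{loop} does not settle that question, because the metric varies along our loop.
\end{remark}

\section{Appendix}
\subsection{Proof of Lemma~\ref{alg}}
Let $\Phi_k=c_k\Phi c_k^{-1}$. It is obtained from $\Phi$ by changing the signs of $f_i$ and $f_j$. Hence an even number of sign changes preserves the spectrum of $\Phi$, and any number of them preserves $|\Phi|$.
\begin{description}
\item[A1] The identity follows from $c_k^2=-1$, $c_ic_j=-c_jc_i=c_k$ and $f_k^*=-f_k$. It implies $4P=\Phi^2+\sum_k\Phi_k^2$, whence the inequality.
\item[A2] One has $2c_k\otimes f_k=\Phi+\Phi_k\geq-2\lambda$, and the spectrum of $c_k\otimes f_k$ is symmetric about $0$. So $|f_k|\leq\lambda$, and $|\Phi|\leq3\lambda$.
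\item[A3] The first two assertions follow from the definition of $p_k$ and from $|p_k|\leq|f_k\psi|$. If $\lambda=|\Phi|$, changing the sign of $f_k$ gives $\lambda-2p_k\leq\lambda$.
\item[A4] In suitable positive orthonormal bases, $u$ is diagonal with entries $u_k\in[0,|u|]$. Then $\Phi(u^*F)=\sum_ku_iu_j\,c_k\otimes f_k$. This expression is affine in each variable, so it is a convex combination of its values at the points $u_k=\pm|u|$. Each of these values is $|u|^2$ times one of $\Phi,\Phi_1,\Phi_2,\Phi_3$.\qed
\end{description}

\end{document}
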